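\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Large solutions and rectifiability]{Large solutions of semilinear elliptic equations and rectifiability in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal solution $U$ of $-\Delta u+u^q=0$ outside a closed set $E\subset\R^N$ and show that it detects the rectifiability of $E$ in every dimension $1\le d\le N-1$. Let $\xi$ be the relative deviation of $|\nabla U|^2/U^{q+1}$ from the value that it takes when $E$ is a $d$-plane. If $(N-2)q<N$ and $E$ is an arbitrary closed set then, up to a set of $\HH^d$-measure zero, $\xi^2|x-z|^{-N}$ is integrable near $z\in E$ exactly when $E$ has a tangent $d$-plane at $z$. For lower content regular sets, and all $q$ for which $d$-planes are not removable, we prove the same result together with a two-sided travelling salesman estimate. In particular, uniform rectifiability is equivalent to a Carleson estimate for $\xi$. We also determine the points at which $U$ has an exact rate of blow-up.
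\vskip 2mm
\noindent keywords: \textit{large solution, blow-up rate, tangent point, uniform rectifiability, travelling salesman theorem, higher codimension.}
\end{abstract}
\maketitle

\section{\bf Introduction}

This paper is concerned with the equation
\begin{equation}\label{eq}
-\Delta u+u^q=0\quad\text{in }\ \Omega=\R^N\setminus E,
\end{equation}
where $N\ge2$, $q>1$ and $E\ne\R^N$ is a non-empty closed set. Put
$$\rho(x)=\dist(x,E),\qquad \alpha=\frac2{q-1}.$$
By the estimate of Keller and Osserman \cite{K,Os}, \eqref{eq} has a largest nonnegative solution $U=U_E$, and $U\le C\rho^{-\alpha}$. We fix an integer $1\le d\le N-1$, write $k=N-d$, and assume throughout that
\begin{equation}\label{range}
(k-2)q<k,\quad\text{that is,}\quad \alpha+2>k.
\end{equation}
When \eqref{range} fails, closed sets of locally finite Hausdorff measure $\HH^d$ are removable \cite{BP}, so that $U=0$ for such sets.

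If $E$ is a $d$-plane then
\begin{equation}\label{flat}
U=c_d\,\rho^{-\alpha},\qquad c_d=\big[\alpha(\alpha+2-N+d)\big]^{1/(q-1)}.
\end{equation}
Near a smooth set \eqref{flat} holds asymptotically; see \cite{LN,BM} for hypersurfaces and \cite{Maz} for submanifolds when $q=\frac{N+2}{N-2}$. Domains with corners are treated in \cite{HS}. For general sets the size of $U$ is determined, up to constants, by capacities \cite{La,MV}. These estimates do not distinguish a plane from a regular Cantor set of the same dimension. We ask whether the finer behaviour of $U$ does.

This question belongs to the problem of describing the rectifiability of sets of higher codimension by means of an elliptic equation; see the introduction of \cite{DEM}. Harmonic measure does not see such sets. David, Feneuil and Mayboroda \cite{DFM} therefore introduced degenerate operators whose coefficients are built from the set. Uniform rectifiability in all codimensions was then characterized through a regularized distance by David, Engelstein and Mayboroda \cite{DEM}, and through the Green function of these operators by Feneuil and Li \cite{FL}; see also \cite{DM}, and \cite{OA} for Riesz transforms. All these results assume Ahlfors regularity.

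Without this assumption the theory is mostly confined to codimension one. In the plane, Bishop and Jones \cite{BJ} described the tangent points and the length of a Jordan curve by square integrals of the Schwarzian derivative. Azzam \cite{Az} proved a travelling salesman estimate for the Green function of a uniform domain. Related results are the solution of Carleson's $\eps^2$-conjecture \cite{JTV,FTV} and the square function criterion of \cite{JW}. In higher codimension there are purely geometric criteria \cite{AS,HV}, but we know of no counterpart of the theorems of Bishop--Jones and Azzam, for any equation. We obtain such counterparts for \eqref{eq}.

\begin{definition}\label{d:thick}
The set $E$ is \emph{thick} if there exist $\kappa>0$ and $r_0\in(0,\infty]$ such that $U\ge\kappa\rho^{-\alpha}$ in $\{0<\rho<r_0\}$. In this case $U>0$ in $\Omega$, and the \emph{discrepancy} of $E$ is the function
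\begin{equation}\label{xi}
\xi=\frac{\alpha+2-k}{\alpha}\,\frac{|\nabla U|^2}{U^{q+1}}-1\ \text{ in }\Omega,\qquad \xi=-1\ \text{ on }E.
\end{equation}
\end{definition}

By \eqref{flat}, $\xi$ vanishes in $\Omega$ when $E$ is a $d$-plane.

\begin{definition}\label{d:reg}
Let $\diam E>0$ and let $\HH^d_\infty$ denote the Hausdorff content. The set $E$ is \emph{lower regular} if $\HH^d_\infty(E\cap B(y,r))\ge cr^d$ for $y\in E$, $0<r<\diam E$. It is \emph{Ahlfors regular} if $cr^d\le\HH^d(E\cap B(y,r))\le Cr^d$ for these $y,r$. It is \emph{uniformly rectifiable} if it is Ahlfors regular and a fixed proportion of each $E\cap B(y,r)$ lies in the image of a ball of radius $r$ in $\R^d$ under a $C$-Lipschitz map.
\end{definition}

\noindent\textit{Remark.} If $(N-2)q<N$ then \emph{every} closed set is thick. Under \eqref{range}, every lower regular set is thick. See Proposition \ref{p:thick}.
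\medskip

\noindent\textit{Notation.} For closed sets, $E_j\to F$ means that $\dist(\cdot,E_j)\to\dist(\cdot,F)$ locally uniformly. A \emph{blow-up} of $E$ at $z\in E$ is a limit of $(E-z)/t_j$ with $t_j\to0$. A set is \emph{rectifiable} if $\HH^d$-almost all of it is covered by countably many Lipschitz images of $\R^d$.

For $z\in E$, $B=B(z,t)$ and a $d$-plane $L$ put, following \cite{AS},
$$\beta(B,L)^2=t^{-d}\int_0^1\HH^d_\infty\big(\{x\in E\cap B:\dist(x,L)>st\}\big)\,s\,ds,$$
and let $\beta(z,t)=\inf_L\beta(B,L)$. The two-sided flatness of $E$ is measured by
$$\vartheta(z,t)=t^{-1}\inf_L\Big(\sup_{E\cap B}\dist(\cdot,L)+\sup_{L\cap B}\dist(\cdot,E)\Big).$$
Fix nested maximal $2^{-j}$-separated sets $\NN_j\subset E$, $j\in\mathbb Z$, and define
\begin{align*}
J(y,r)&=r^d+\sum_{2^{-j}\le r}\ \sum_{z\in\NN_j\cap B(y,r)}\beta(z,3\cdot2^{-j})^2\,2^{-jd},\\
I(y,r)&=r^d+\int_{B(y,r)}\xi^2\rho^{-k}\,dx.
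\end{align*}
The last integrand is $+\infty$ on $E$. Thus $I(y,r)<\infty$ requires that $E\cap B(y,r)$ have Lebesgue measure zero.
\medskip

We now state our results. The first one identifies the points at which \eqref{flat} holds asymptotically. We say that $\rho^\alpha U$ has approximate limit $\ell$ at $z$ if, for every $\eps>0$, the set $\{x\in\Omega:|\rho^\alpha U-\ell|<\eps\}$ has Lebesgue density $1$ at $z$.

\begin{theorem}\label{t:rate}
Let $E$ be thick.

(i) If $\rho^\alpha U$ has an approximate limit at $z\in E$, this limit is one of the numbers $c_m$, where $m$ is an integer, $0\le m\le N-1$ and $m>N-2-\alpha$. The limit exists and equals $c_m$ if and only if every blow-up of $E$ at $z$ is an $m$-plane.

(ii) If $E$ is Ahlfors regular, then $E$ is rectifiable if and only if $\rho^\alpha U$ has an approximate limit at $\HH^d$-almost every point of $E$.
\end{theorem}

\begin{theorem}\label{t:tst}
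(i) Let $E$ be thick, $y\in E$ and $0<r<r_0/20$. Then
\begin{equation}\label{tst1}
\HH^d(E\cap B(y,r))+J(y,r)\le C\,I(y,30r),
\end{equation}
where $C=C(N,q,d,\kappa)$. If the right hand side is finite, $E\cap B(y,r)$ is rectifiable.

(ii) Let $E$ be lower regular, $y\in E$ and $0<r\le2\diam E$, $r<\infty$. Then \eqref{tst1} holds and
\begin{equation}\label{tst2}
I(y,r)\le C\,J(y,Cr),
\end{equation}
with constants depending only on $N,q,d$ and the constant of lower regularity.
\end{theorem}

\begin{corollary}\label{c:curve}
Let $d=1$ and let $E$ be compact and connected, $\diam E>0$. Then, with $C=C(N,q)$,
$$C^{-1}\HH^1(E)\le\diam E+\int_{\{\rho<\diam E\}}\xi^2\rho^{1-N}dx\le C\,\HH^1(E).$$
\end{corollary}

\begin{theorem}\label{t:ur}
For a lower regular set $E$ the following are equivalent. Here $y\in E$ and $0<r<\diam E$ are arbitrary.

(i) $E$ is uniformly rectifiable.

(ii) $\int_{B(y,r)}\xi^2\rho^{-k}dx\le Cr^d$.

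(iii) $E$ is Ahlfors regular and, for every $\eps>0$,
$$\int_{Z_\eps\cap B(y,r)}\rho^{-k}dx\le C(\eps)r^d,\qquad Z_\eps:=\{x\in\Omega:|\rho^\alpha U-c_d|>\eps\}.$$
\end{theorem}

The last theorem requires no hypothesis on the measure, the density or the topology of $E$.

\begin{definition}\label{d:tan}
A point $z\in E$ is a \emph{tangent point} if there is a $d$-plane $P\ni z$ such that $\dist(x,P)=o(|x-z|)$ as $x\to z$, $x\in E$.
\end{definition}

\begin{theorem}\label{t:tan}
Let $E$ be thick; for instance, let $(N-2)q<N$ and let $E$ be any closed set. Put
$$S(z)=\int_{B(z,1)}\frac{\xi(x)^2}{|x-z|^N}\,dx,\qquad \mathcal G=\{z\in E:S(z)<\infty\}.$$
Then $\mathcal G$ is a countable union of sets which are bi-Lipschitz equivalent to subsets of $\R^d$. Moreover $\mathcal G$ coincides with the set of tangent points of $E$, up to a set of $\HH^d$-measure zero.
\end{theorem}

For $N\ge3$ and $q=\frac{N+2}{N-2}$, a multiple of $U^{4/(N-2)}|dx|^2$ is the Loewner--Nirenberg metric, and \eqref{range} reads $d>\frac{N-2}2$. When $(N-2)q\ge N$ some hypothesis such as thickness is needed, since $U$ does not see removable parts of $E$. For $d=N-1$ our statements involve both sides of $E$; we do not treat the one-sided problem.

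The proofs rest on the function $\phi=\frac12(U/c_d)^{1-q}$, extended by zero to $E$. It is comparable to $\rho^2$, it is of class $C^{1,1}$ across $E$, and both $\Delta\phi-k$ and $|\nabla\phi|^2-2\phi$ are controlled by $\xi$. Estimates for the Poisson equation in full balls then force $D^2\phi$ to be close to a projection of rank $k$. The description of a submanifold by the Hessian of its squared distance is due to De Giorgi and Ambrosio--Soner \cite{AmS}. The approximation by quadratic polynomials is familiar from the singular set in the obstacle problem \cite{Ca}.

Section 2 collects auxiliary facts, and Section 3 contains the estimates of $D^2\phi$. Theorem \ref{t:rate} is proved in Section 4. In Section 5 we bound the discrepancy from above. Theorem \ref{t:tst}, Corollary \ref{c:curve} and Theorem \ref{t:ur} are proved in Section 6, and Theorem \ref{t:tan} in Section 7.

\section{\bf Definitions and auxiliary results}

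We write $B_r=B(0,r)$. Unless indicated otherwise, constants depend only on $N,q,d$ and the constant of thickness or regularity. The maximal solution is the limit of the boundary blow-up solutions in a smooth bounded exhaustion of $\Omega$. It obeys the similarity rule
\begin{equation}\label{sim}
U_{(E-y)/a}(x)=a^\alpha U_E(y+ax).
\end{equation}
This transformation preserves $\xi$, $\rho^\alpha U$ and $\kappa$, and replaces $r_0$ by $r_0/a$.

\begin{proposition}\label{p:thick}
(i) If $(N-2)q<N$, every closed set is thick, with $r_0=\infty$.

(ii) If $E$ is lower regular and $A\ge1$, then $E$ is thick with $r_0=A\diam E$. The constant $\kappa$ depends only on $N,q,d,A$ and the constant of lower regularity.
\end{proposition}

This is a consequence of the capacitary estimates in \cite{La,MV}. A direct proof is given in the Appendix.

For a thick set $E$ put
$$v=(U/c_d)^{-1/\alpha}\ \text{ in }\Omega,\qquad v=0\ \text{ on }E,\qquad\phi=v^2/2.$$
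Equation \eqref{eq} and definition \eqref{xi} become
\begin{equation}\label{veq}
|\nabla v|^2=1+\xi,\qquad v\Delta v=k-1+(\alpha+1)\xi\qquad\text{in }\Omega.
\end{equation}

\begin{lemma}\label{l:phi}
In $\{0<\rho<r_0\}$ we have $C^{-1}\rho\le v\le C\rho$ and $|\nabla v|+\rho|D^2v|\le C$. In $\{\rho<r_0\}$ the function $\phi$ is locally $C^{1,1}$, it vanishes on $E$ together with its gradient, and almost everywhere
\begin{equation}\label{phieq}
|D^2\phi|\le C,\qquad|\nabla\phi|^2-2\phi=2\phi\,\xi,\qquad|\Delta\phi-k|\le(\alpha+2)|\xi|.
\end{equation}
\end{lemma}

\begin{proof}
The Keller--Osserman bound and interior estimates give $|D^iU|\le C\rho^{-\alpha-i}$, $i\le2$. With thickness, this yields the bounds on $v$. Hence $\phi\le C\rho^2$, $|\nabla\phi|\le C\rho$ and $|D^2\phi|\le C$ off $E$, so that $\phi\in C^{1,1}$. In $\Omega$, \eqref{veq} gives $\Delta\phi=k+(\alpha+2)\xi$. Almost everywhere on $E$ we have $D^2\phi=0$, and there $k<(\alpha+2)|\xi|$.
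\end{proof}

\begin{lemma}\label{l:rigid}
Let $\psi$ be a $C^1$ function in a connected open set. Suppose that $|\nabla\psi|^2=2\psi$ and that $\Delta\psi$ equals a constant $k'$ in the sense of distributions. Then $D^2\psi$ is a constant orthogonal projection of rank $k'$. If $k'=0$ then $\psi=0$.
\end{lemma}

\begin{proof}
The function $\psi$ is smooth and $D^2\psi$ is harmonic. Applying $\Delta$ to $|\nabla\psi|^2=2\psi$ we get $|D^2\psi|^2=k'$. Applying $\Delta$ once more we get $D^3\psi=0$. Finally, differentiation of $|\nabla\psi|^2=2\psi$ gives $D^2\psi\,\nabla\psi=\nabla\psi$ and then $(D^2\psi)^2=D^2\psi$.
\end{proof}

Next we recall the geometric results that will be used. Let $K_{A,\eps}(y,r)$ be the sum of $2^{-jd}$ over all pairs $(j,z)$ such that
$$2^{-j}\le r,\qquad z\in\NN_j\cap B(y,r),\qquad\vartheta(z,A2^{-j})>\eps.$$
If $B\subset B'$ have comparable radii then $\beta(B,L)\le C\beta(B',L)$. Therefore the sum obtained from $J(y,r)$ by replacing the factor $3$ with another constant is at most $CJ(y,Cr)$. Also, $\beta$ is at most a constant times the $\beta_\infty$-number of Jones, and at most a constant times the $\beta_2$-number of $\HH^d|_E$.

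\begin{theorem}\label{t:known}
(a) {\rm(Azzam--Schul \cite{AS}; see also \cite{AV}.)} Let $E$ be lower regular, $A\ge1$ and $\eps>0$. There is $C$, depending also on $A$ and $\eps$, such that for $y\in E$ and $0<r\le A\diam E$,
$$\HH^d(E\cap B(y,r))+K_{A,\eps}(y,r)\le CJ(y,Cr).$$

(b) {\rm(David--Semmes \cite{DS1,DS2}.)} An Ahlfors regular set is uniformly rectifiable if and only if $K_{A,\eps}(y,r)\le C(A,\eps)r^d$ for all $A,\eps,y,r$. In this case $J(y,r)\le Cr^d$.

(c) {\rm(Jones \cite{Jo}, Okikiolu \cite{Ok}.)} If $d=1$ and $E$ is compact and connected, then $J(y,r)\le C(r+\HH^1(E))$.

(d) {\rm(\cite[Chapters 15, 16]{Mat}.)} Let $F$ be a rectifiable Borel set with $\HH^d(F)<\infty$. For almost every $z\in F$ there is a $d$-plane $P$ such that $\HH^d|_{(F-z)/t}\to\HH^d|_P$ weakly as $t\to0$. An Ahlfors regular set is rectifiable if and only if, at almost every point, all its blow-ups are $d$-planes.
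\end{theorem}

If $E$ is bounded and lower regular, the scales comparable to $\diam E$ contribute $O((\diam E)^d)$ to $I$, $J$ and $K_{A,\eps}$. We use this without further comment.

The following lemma is standard; compare \cite{DS1,AS}. We denote by $\pi_L$ the nearest point projection onto $L$.

\begin{lemma}\label{l:planes}
Let $E$ be lower regular, $z\in E$, $t\le A\diam E$ and $B=B(z,t)$. There are $\delta_0,C>0$, depending also on $A$, with the following property. If $0<\delta\le\delta_0$ and $\beta(B,L)+\beta(B,L')\le\delta$, then
$$|\pi_L(x)-\pi_{L'}(x)|\le C\delta\,(t+|x-z|)\qquad\forall x\in\R^N.$$
\end{lemma}

\begin{proof}
Let $F$ be the set of points of $E\cap B$ within distance $C_1\delta t$ of both planes. By Chebyshev's inequality, $\HH^d_\infty(F)\ge ct^d$ if $C_1$ is large. The $\theta t$-neighbourhood of a plane of dimension less than $d$ meets $B$ in a set of content at most $C\theta t^d$. Hence, for a small fixed $\theta$, we can choose $x_0,\dots,x_d\in F$, each at distance at least $\theta t$ from the affine span of the preceding ones. Both $L$ and $L'$ pass within $C_1\delta t$ of the vertices of this nondegenerate simplex, which implies the assertion.
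\end{proof}

\section{\bf Estimates of the Hessian and bi-Lipschitz charts}

In this section $E$ is thick. For $z\in E$ and $0<t<r_0$ define
$$e(z,t)^2=\fint_{B(z,t)}\xi^2dx,\qquad b(z,t)^2=\min_\Pi\fint_{B(z,t)}|D^2\phi-\Pi|^2dx,$$
where $\Pi$ ranges over the orthogonal projections of rank $k$. Let $\Pi(z,t)$ be a minimizer. Both $e$ and $b$ are bounded, and they are continuous in $z$.

\begin{proposition}\label{p:decay}
Let $z,z'\in E$, $t<r_0$ and $B(z',\theta t)\subset B(z,t/2)$. Then
\begin{equation}\label{decay}
b(z',\theta t)\le C\theta\,b(z,t)+C\theta^{-N/2}e(z,t).
\end{equation}
\end{proposition}

\begin{proof}
Let $o(z,t)$ be the $L^2$ mean oscillation of $D^2\phi$ on $B(z,t)$.
\medskip

\noindent{\bf Assertion 1.} $b(z,t)\le C(o(z,t)+e(z,t))$.
\medskip

We may assume that $z=0$, $t=1$. Write $o,e$ for the two quantities and let $M$ be the mean of $D^2\phi$ on $B_1$. By Poincar\'e's inequality there is a quadratic polynomial $p$, with bounded coefficients, such that $D^2p=M$ and $\|\phi-p\|_{W^{1,2}(B_1)}\le Co$. By \eqref{phieq},
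$$\big\||\nabla p|^2-2p\big\|_{L^2(B_1)}\le C(o+e).$$
The polynomial on the left has Hessian $2(M^2-M)$. Hence each eigenvalue of $M$ is within $C(o+e)$ of $0$ or $1$, and $M$ is within $C(o+e)$ of an orthogonal projection. Since $|\operatorname{tr}M-k|\le Ce$, this projection has rank $k$ when $o+e$ is small. Otherwise the assertion follows from the boundedness of $b$.
\medskip

The rest is the usual Campanato argument. Let $\psi$ be the Newtonian potential with $\Delta\psi=(\Delta\phi-k)\mathbf 1_{B(z,t)}$. Then
$$\|D^2\psi\|_{L^2(\R^N)}=\|\Delta\psi\|_{L^2(\R^N)}\le Ct^{N/2}e(z,t).$$
The matrix function $D^2(\phi-\psi)-\Pi(z,t)$ is harmonic in $B(z,t)$. So its oscillation on $B(z',\theta t)$ is at most $C\theta(b(z,t)+e(z,t))$. It follows that $o(z',\theta t)$ is bounded by the right hand side of \eqref{decay}. The same is true of $e(z',\theta t)$, and Assertion 1 completes the proof.
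\end{proof}

\begin{lemma}\label{l:flat}
For every $\theta>0$ there is $\delta>0$ such that, if $z\in E$, $t<r_0$ and $e(z,t)\le\delta$, then $E\cap B(z,t/2)$ lies within distance $\theta t$ of a $d$-plane.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $E_j$ with $z=0$, $t=1$ and $e\to0$. A subsequence of the functions $\phi_j$ converges in $C^1(\bar B_1)$. By \eqref{phieq} and Lemma \ref{l:rigid}, the limit is $|\Pi x|^2/2$ with $\Pi$ of rank $k$. Since $\phi_j=0$ on $E_j$, the sets $E_j\cap B_{1/2}$ lie in arbitrarily small neighbourhoods of $\ker\Pi$, a contradiction.
\end{proof}

Let $\chi$ be a radial mollifier supported in $B_1$, let $\chi_t=t^{-N}\chi(\cdot/t)$, and assume that $r_0>4$. For $j\ge0$ and $z\in E$ put
$$t_j=2^{-j},\quad X_j=\nabla\phi*\chi_{t_j},\quad b_j(z)=b(z,4t_j),\quad\Pi_j(z)=\Pi(z,4t_j).$$
Then, in $B(z,3t_j)$,
\begin{equation}\label{moll}
|DX_j-\Pi_j(z)|+t_j|D^2X_j|+t_j^{-1}|X_j-X_{j+1}|\le Cb_j(z).
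\end{equation}
For the last term we use Poincar\'e's inequality and the fact that convolution with $\chi_{t_j}-\chi_{t_{j+1}}$ annihilates affine functions. Since $X_i(z)\to\nabla\phi(z)=0$, we deduce that
\begin{equation}\label{tele}
|X_j(z)|\le C\sum_{i\ge j}t_i\,b_i(z)\qquad\forall z\in E.
\end{equation}

The next proposition is of Reifenberg type. The principle that square summable tilts give a bi-Lipschitz map is due to Toro \cite{To} and David--Toro \cite{DT}. Here the map can be written down directly in terms of $\phi$.

\begin{proposition}\label{p:chart}
There is $\eps_0>0$ with the following property. Let $G\subset E$, $\diam G\le1$, and suppose that $\sum_{j\ge0}b_j(z)^2\le\eps_0^2$ for all $z\in G$. Then there is $f:G\to\R^d$ such that
\begin{equation}\label{bilip}
\tfrac12|y-z|\le|f(y)-f(z)|\le2|y-z|\qquad\forall y,z\in G.
\end{equation}
\end{proposition}

\begin{proof}
Put $T_j(x)=x-DX_j(x)X_j(x)$. Fix $n\ge1$. For $z\in G$ define
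$$z_n=z,\qquad z_{j-1}=T_j(z_j)\quad(j=n,\dots,1),\qquad\sigma_j(z)=|X_j(z_j)|/t_j.$$

\noindent{\bf Assertion 1.} $|z_j-z|\le C\eps_0t_j$ and $\sum_{j=0}^n\sigma_j(z)^2\le C\eps_0^2$.
\medskip

By \eqref{tele}, $\sigma_n\le C\eps_0$. Suppose that $\sigma_j\le C_1\eps_0$ and $|z_j-z|\le2C_1\eps_0t_j$, where $4C_1\eps_0<1$. By \eqref{moll}, $|z_{j-1}-z_j|\le2\sigma_jt_j$, so that $|z_{j-1}-z|\le2C_1\eps_0t_{j-1}<t_j$. Again by \eqref{moll},
$$X_j(z_{j-1})=\big(\mathrm{Id}-\Pi_j(z)+O(\eps_0)\big)X_j(z_j),$$
and $|X_{j-1}-X_j|\le Ct_{j-1}b_{j-1}(z)$ at $z_{j-1}$. Since $t_j=t_{j-1}/2$, for small $\eps_0$ we obtain
$$\sigma_{j-1}\le\tfrac34\sigma_j+Cb_{j-1}(z).$$
This closes the induction if $C_1$ is large, and it gives the bound on $\sum\sigma_j^2$.
\medskip

Now let $y,z\in G$ with $|y-z|>t_n$. Choose $0\le l<n$ such that $t_{l+1}<|y-z|\le t_l$. For $j\le l$ put
$$Y_j=y_j-z_j,\quad\Pi_j=\Pi_j(z),\quad\gamma_j=\sigma_j(y)+\sigma_j(z)+b_j(z),\quad\nu_j=\frac{|\Pi_jY_j|}{|Y_j|}.$$
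Then $\sum\gamma_j^2\le C\eps_0^2$ and $y_j,z_j\in B(z,2t_j)$. By Assertion 1, $|Y_l|=(1+O(\eps_0))|y-z|$. By \eqref{moll},
$$|\Pi_lY_l|\le|X_l(y_l)-X_l(z_l)|+Cb_l(z)|Y_l|,$$
so that $\nu_l\le C\eps_0$.

In $B(z,2t_j)$ the map $X_j$ differs from an affine map by $O(b_j(z)t_j)$. Hence $|X_j|\le C\gamma_jt_j$ on the segment $[y_j,z_j]$. Write $DX_j=\Pi_j+H$, where $|H|\le C\gamma_j$. On this segment
$$DT_j=\mathrm{Id}-(DX_j)^2-(D^2X_j)X_j=\mathrm{Id}-\Pi_j-\Pi_jH-H\Pi_j+O(\gamma_j^2).$$
Integrating along the segment we find
$$|\Pi_jY_{j-1}|\le C\gamma_j|Y_j|,\qquad|(\mathrm{Id}-\Pi_j)(Y_{j-1}-Y_j)|\le C(\gamma_j\nu_j+\gamma_j^2)|Y_j|.$$
Also $|\Pi_{j-1}-\Pi_j|\le C(\gamma_{j-1}+\gamma_j)$. By downward induction, $Y_j\ne0$ and
$$|Y_{j-1}|=\big(1+O(\nu_j^2+\gamma_j^2)\big)|Y_j|,\qquad\nu_{j-1}\le C(\gamma_{j-1}+\gamma_j).$$
Consequently $|Y_0|=(1+O(\eps_0))|y-z|$ and $\nu_0\le C\eps_0$.

Fix $z^*\in G$. By \eqref{moll}, $|\Pi_0(z)-\Pi_0(z^*)|\le C\eps_0$ on $G$. The maps $f_n(z)=(\mathrm{Id}-\Pi_0(z^*))z_0$ take values in a fixed $d$-dimensional space and are uniformly bounded. If $\eps_0$ is small, they satisfy \eqref{bilip} whenever $|y-z|>t_n$. A subsequence converges on a countable dense subset of $G$, and the limit extends by continuity to the required map.
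\end{proof}

\section{\bf The rate of blow-up}

\begin{proposition}\label{p:limit}
Let $E_j\ni0$ be thick sets with the same constant $\kappa$ and with radii $r_0$ tending to infinity.

(i) Suppose that, for some $\ell$ and all $R,\eps>0$,
$$\big|B_R\setminus\{x\in\Omega_j:|\rho_j^\alpha U_j-\ell|<\eps\}\big|\to0.$$
Then $\ell=c_m$ for an integer $m$ as in Theorem \ref{t:rate}, and every subsequential limit of $E_j$ is an $m$-plane.

(ii) Suppose that $E_j$ converges to an $m$-plane $P$, $m\le N-1$. Then $m>N-2-\alpha$ and $\rho_j^\alpha U_j\to c_m$ locally uniformly in $\R^N\setminus P$.
\end{proposition}

\begin{proof}
(i) Clearly $\ell\ge\kappa$. In this proof we normalize by $v_j=(U_j/\ell)^{-1/\alpha}$, $\phi_j=v_j^2/2$. The size and derivative bounds of Lemma \ref{l:phi} remain valid, and
$$\Delta\phi_j=k'+(\alpha+2)(|\nabla v_j|^2-1)\ \text{ in }\Omega_j,\qquad k':=\alpha+2-\ell^{q-1}/\alpha.$$
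Let $g_j(x)$ be the mean of $|v_j/\rho_j-1|$ over $B(x,\rho_j(x)/2)$. By the hypothesis and Fubini's theorem,
\begin{equation}\label{gj}
|E_j\cap B_R|\to0,\qquad\int_{B_R\cap\Omega_j}g_j\le C\int_{B_{2R}\cap\Omega_j}|v_j/\rho_j-1|\to0.
\end{equation}
We claim that, for $0<\delta<1/4$, $x\in B_R\cap\Omega_j$ and large $j$,
\begin{equation}\label{gradj}
\big||\nabla v_j(x)|-1\big|\le C\delta+C\delta^{-2N-1}g_j(x).
\end{equation}
To see this, rescale so that $\rho_j(x)=1$. Since $v_j-\rho_j$ is Lipschitz, averaging over balls of radius $\delta^2$ gives $|v_j-\rho_j|\le C\delta^2+C\delta^{-2N}g_j(x)$ in $\bar B(x,\delta)$. On this ball the maximum of $\rho_j(x)-\rho_j$ is $\delta$, while the maximum of $v_j(x)-v_j$ is $\delta|\nabla v_j(x)|+O(\delta^2)$. This proves \eqref{gradj}.

By \eqref{gj} and \eqref{gradj}, $\Delta\phi_j\to k'$ and $|\nabla\phi_j|^2-2\phi_j\to0$ in $L^1_{loc}(\R^N)$. By Lemma \ref{l:rigid}, every subsequential $C^1_{loc}$ limit of $\phi_j$ has the form $|\Pi x|^2/2$, where $\Pi$ is a projection of rank $k'$. Since $\phi_j$ is comparable to $\rho_j^2$, the corresponding sets converge to $\ker\Pi$.

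It remains to exclude $k'=0$. By \eqref{gj} there are $x_j\in B_1\cap\Omega_j$ with $g_j(x_j)\to0$. Rescale $B(x_j,\rho_j(x_j))$ to $B_1$. Along a subsequence, $v_j$ converges in $C^1(B_{1/2})$ to a positive function $w$ which is a distance function. Thus $|\nabla w|=1$, and Lemma \ref{l:rigid} applied to $w^2/2$ gives $k'\ne0$. The assertion follows with $m=N-k'$.
\medskip

(ii) As in \cite[Section 6]{BhM}, we use similarity to reduce the assertion to uniqueness in the limit domain. Let $\rho=\dist(\cdot,P)$. Any subsequential limit $u$ of $U_j$ solves \eqref{eq} outside $P$, and $\kappa\le\rho^\alpha u\le C$. Let $M=\sup\rho^\alpha u$ and take a maximizing sequence. Use translations along $P$ and the rescaling \eqref{sim} to move its points to unit vectors orthogonal to $P$. In the limit we get a solution $\bar u\le M\rho^{-\alpha}$ with equality at such a vector. Comparing Laplacians at that point,
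$$M^q\le M\alpha(\alpha+2-N+m).$$
Hence $m>N-2-\alpha$ and $M\le c_m$. In the same way $\inf\rho^\alpha u\ge c_m$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:rate}:} For (i), apply Proposition \ref{p:limit} to $E_j=(E-z)/s_j$ with $s_j\to0$. Every such sequence has a convergent subsequence. For (ii), note that blow-ups of an Ahlfors regular set are Ahlfors regular, so that only $m=d$ can occur. Now use (i) and Theorem \ref{t:known}(d). \qed

\section{\bf Upper estimate of the discrepancy}

We compare $v$ with a function $w$ that nearly satisfies the equations of the distance to a $d$-plane. A comparison of this kind was used for Green functions in \cite{DFM2}. Here the absorption term controls the ratio $w/v$ itself, as well as its gradient.

\begin{proposition}\label{p:comp}
Let $E$ be thick and let $O\subset\{0<\rho<r_0\}$ be open. Let $w\in C^2(O)$ satisfy $M^{-1}\rho\le w\le M\rho$ and $|\nabla w|+\rho|\Delta w|\le M$. Put
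$$a=\big||\nabla w|^2-1\big|+|w\Delta w-k+1|.$$
Then, for every Lipschitz function $\eta\ge0$ with compact support in $O$,
\begin{equation}\label{comp}
\int\xi^2\eta\,\rho^{-k}dx\le C(M)\int\big(a^2\eta+\rho|\nabla\eta|\big)\rho^{-k}dx.
\end{equation}
\end{proposition}

\begin{proof}
Write $U=c_dfw^{-\alpha}$, that is, $f=(w/v)^\alpha$. Then $f$, $1/f$, $w|\nabla f|$ and $a$ are bounded. Put $\lambda=c_d^{q-1}=\alpha(\alpha+2-k)$. Since $\Delta w^{-\alpha}=(\lambda+O(a))w^{-\alpha-2}$, equation \eqref{eq} gives
$$w^2\Delta f-2\alpha w\nabla w\cdot\nabla f=\lambda(f^q-f)+O(a).$$
Let $h=(f-1)^2/2$ and
$$V=w^{2-k}\nabla h-(2\alpha+2-k)\,h\,w^{1-k}\nabla w.$$
Then $|V|\le C\rho^{1-k}$. As $\operatorname{div}(w^{1-k}\nabla w)=O(a)w^{-k}$, we obtain
\begin{align*}
w^k\operatorname{div}V&=w^2\Delta h-2\alpha w\nabla w\cdot\nabla h+O(ah)\\
&=w^2|\nabla f|^2+\lambda(f^q-f)(f-1)+O(a|f-1|)\\
&\ge w^2|\nabla f|^2+c(f-1)^2-Ca^2.
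\end{align*}
On the other hand $v=wf^{-1/\alpha}$, so that $|\xi|\le C(a+|f-1|+w|\nabla f|)$. Therefore $\xi^2w^{-k}\le C\operatorname{div}V+C'a^2w^{-k}$. Multiply by $\eta$ and integrate by parts.
\end{proof}

\section{\bf The travelling salesman estimates}

\subsection{\bf From the equation to the set}
\mbox{}\medskip

\noindent{\bf Proof of Theorem \ref{t:tst}(i):} Increase $r$ to the nearest power of $2$ and rescale. Thus we may assume that $y=0$, $r=1$, $r_0>8$, and we must bound the left hand side of \eqref{tst1} by $CI(0,15)$. Assume that this quantity is finite. Put
$$\Lambda_j=\sum_{z\in\NN_j\cap B_{5+2t_j}}b(z,8t_j)^2\,t_j^d,\qquad\Lambda=\sum_{j\ge0}\Lambda_j,$$
and define $\Lambda_j'$ like $\Lambda_j$, with $e$ in place of $b$. For fixed $j$ the balls $B(z,8t_j)$ have bounded overlap. Hence
\begin{equation}\label{sume}
\sum_{j\ge0}\Lambda_j'\le C\sum_{j\ge0}t_j^{-k}\int_{B_{15}\cap\{\rho<8t_j\}}\xi^2dx\le C\int_{B_{15}}\xi^2\rho^{-k}dx.
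\end{equation}

\noindent{\bf Assertion 1.} $\Lambda\le CI(0,15)$.
\medskip

Let $\theta=2^{-n}$, $n\ge2$, and let $\delta$ be given by Lemma \ref{l:flat}. Fix $z\in\NN_j$, put $t=8t_j$, and consider the points $z'\in\NN_{j+n}$ with $|z'-z|\le t_j$. If $e(z,t)\le\delta$, there are at most $C\theta^{-d}$ of them, and we apply \eqref{decay} to each. If $e(z,t)>\delta$, there are at most $C\theta^{-N}$ of them, and $b(z',\theta t)\le C\le C\delta^{-1}e(z,t)$. In both cases
$$\theta^d\sum_{z'}b(z',\theta t)^2\le C\theta^2b(z,t)^2+C(\theta)e(z,t)^2,$$
where the first constant does not depend on $\theta$. Every point counted in $\Lambda_{j+n}$ is within $t_j$ of a point counted in $\Lambda_j$. So, for a large fixed $n$,
$$\Lambda_{j+n}\le\tfrac12\Lambda_j+C\Lambda_j'.$$
Since $\Lambda_0,\dots,\Lambda_{n-1}\le C$, the assertion follows from \eqref{sume}.
\medskip

\noindent{\bf Assertion 2.} $E\cap B_1$ is rectifiable and $\HH^d(E\cap B_1)\le C(1+\Lambda)$.
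\medskip

Note that
\begin{equation}\label{near}
b_j(x)\le Cb(z,8t_j)\qquad\text{if }x,z\in E,\ |x-z|\le4t_j.
\end{equation}
Let $G_n$ be the set of $x\in E\cap B_1$ with $\sum_{j\ge n}b_j(x)^2\le\eps_0^2$. These Borel sets increase with $n$. By Proposition \ref{p:chart}, applied at scale $t_n$, the set $G_n$ is rectifiable and its measure in any closed ball of radius $2t_n$ is at most $Ct_n^d$. In particular $\HH^d(G_0)\le C$. If $x\in G_{n+1}\setminus G_n$, then $\sum_jb_j(x)^2\mathbf 1_{G_{j+1}}(x)>\eps_0^2$. Therefore, by \eqref{near},
$$\eps_0^2\,\HH^d\Big(\bigcup_nG_n\setminus G_0\Big)\le\sum_{j\ge0}\int_{G_{j+1}}b_j^2\,d\HH^d\le C\Lambda.$$
On the rest of $E\cap B_1$ we have $\sum b_j^2=\infty$. If this Borel set had positive $\HH^d$-measure, by Frostman's lemma it would carry a measure $\mu\ne0$ with $\mu(B(x,t))\le t^d$. This is impossible, because \eqref{near} gives $\int\sum b_j^2\,d\mu\le C\Lambda$.
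\medskip

\noindent{\bf Assertion 3.} $J(0,1)\le C(1+\Lambda)$.
\medskip

For $z\in\NN_j\cap B_1$ let $L$ be the $d$-plane $\{x:\Pi_j(z)(x-z+X_j(z))=0\}$. Given $x\in E\cap B(z,3t_j)$, choose $x_i\in\NN_i$ with $|x-x_i|\le t_i$. By \eqref{moll}, \eqref{tele} and \eqref{near},
$$\dist(x,L)\le|X_j(x)|+Ct_jb_j(z)\le Ct_j\sup_{i\ge j}2^{(j-i)/2}b(x_i,8t_i).$$
Thus the points of $E\cap B(z,3t_j)$ at distance more than $3st_j$ from $L$ are covered by the balls $\bar B(x',t_i)$ for which
$$i\ge j,\qquad x'\in\NN_i\cap B(z,4t_j),\qquad C2^{(j-i)/2}b(x',8t_i)>s.$$
Integrating against $s\,ds$ we get
$$\beta(z,3t_j)^2t_j^d\le C\sum_{i\ge j}2^{j-i}\sum_{x'\in\NN_i\cap B(z,4t_j)}b(x',8t_i)^2t_i^d.$$
Summation over $z$ and $j$ proves the assertion, and with it part (i). \qed

\subsection{\bf From the set to the equation}
\mbox{}\medskip

\noindent{\bf Proof of Theorem \ref{t:tst}(ii):} Inequality \eqref{tst1} follows from part (i) and Proposition \ref{p:thick}. To prove \eqref{tst2}, put $J=J(y,C_0r)$ with $C_0$ large, and assume that $J<\infty$. By Theorem \ref{t:known}(a), $E\cap B(y,r)$ has Lebesgue measure zero.

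Decompose $\Omega$ into dyadic Whitney cubes $W$ of side $\ell_W$, with $\diam W\le\dist(W,E)\le4\diam W$. Let $W^*=\frac98W$ and let $\{\chi_W\}$ be the usual partition of unity subordinate to $\{W^*\}$. We consider only cubes such that $W^*$ meets $B(y,2r)$.

If $\ell_W=2^{-j}$, choose $z_W\in\NN_j$ within distance $C\ell_W$ of $W$. Each pair $(j,z)$ arises from a bounded number of cubes. By lower regularity and Theorem \ref{t:known}(a),
\begin{equation}\label{count}
\sum_{\ell_W=2^{-j}}\ell_W^d\le C\HH^d(E\cap B(y,Cr))\le CJ\qquad\forall j.
\end{equation}
Put $B_W=B(z_W,A\ell_W)$. Here $A=A(N)$ is so large that $W^*\subset\frac12B_W$, and that $B(z_{W'},\ell_{W'})\subset B_W$ whenever $W^*$ meets $W'^*$. Choose a $d$-plane $L_W$ with
$$\beta_W:=\beta(B_W,L_W)\le\beta(z_W,A\ell_W)+\ell_W/r.$$
By the definition of $J$ and \eqref{count}, $\sum_W\beta_W^2\ell_W^d\le CJ$.

Call $W$ \emph{good} if $\ell_W/4\le\dist(\cdot,L_W)\le2A\ell_W$ on $W^*$, and \emph{bad} otherwise. We claim that, for a small fixed $\eps$, the cube $W$ is good if $\beta_W\le\eps$ and $\vartheta(z_W,A\ell_W)\le\eps$. Indeed, let $L'$ be a plane with two-sided error at most $2\eps A\ell_W$ in $B_W$. For $x\in W^*$ we have $\pi_{L'}(x)\in B_W$, and so
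$$\ell_W/2\le\rho(x)\le\dist(x,L')+2\eps A\ell_W,\qquad\dist(x,L')\le A\ell_W.$$
Moreover $\beta(B_W,L')\le C\eps$, and Lemma \ref{l:planes} shows that the distances from $x$ to $L_W$ and $L'$ differ by at most $C\eps\ell_W$. This proves the claim. Put $\tilde\beta_W=\beta_W$ for good cubes and $\tilde\beta_W=1$ for bad cubes. By the claim and Theorem \ref{t:known}(a),
\begin{equation}\label{tildeb}
\sum_W\tilde\beta_W^2\,\ell_W^d\le CJ.
\end{equation}

Let $w_W=\dist(\cdot,L_W)$ if $W$ is good and $w_W=\ell_W$ if $W$ is bad. The function $w=\sum\chi_Ww_W$ satisfies the hypotheses of Proposition \ref{p:comp} in $O=\Omega\cap B(y,2r)$. Furthermore
\begin{equation}\label{abound}
a(x)\le C\sum_{W^*\ni x}\tilde\beta_W\qquad\forall x\in O.
\end{equation}
Since $a$ is bounded, it suffices to check this when the sum, say $\delta$, is small. Then all the cubes involved are good. Fix one of them, $W$. For any other, $W'$, apply Lemma \ref{l:planes} in $B(z_W,\ell_W)\subset B_W\cap B_{W'}$. As $w_W(x)=|x-\pi_{L_W}(x)|$, this gives $\ell_W^{i-1}|D^i(w_{W'}-w_W)(x)|\le C\delta$ for $i\le2$. The same bound follows for $w-w_W=\sum\chi_{W'}(w_{W'}-w_W)$. Finally $|\nabla w_W|=1$ and $w_W\Delta w_W=k-1$, which proves \eqref{abound}.

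Put
\begin{equation}\label{omega}
\omega(s)=\min\{1,(s-1)_+\}.
\end{equation}
Apply \eqref{comp} with $\eta=\zeta\,\omega(\rho/\tau)$, where $\zeta$ is a cutoff function supported in $B(y,2r)$, $\zeta=1$ in $B(y,r)$ and $|\nabla\zeta|\le C/r$. By \eqref{tildeb} and \eqref{abound}, $\int a^2\eta\rho^{-k}\le CJ$. Also
$$\rho|\nabla\eta|\le C\rho/r+C\mathbf 1_{\{\tau\le\rho\le2\tau\}},$$
so that $\int\rho|\nabla\eta|\rho^{-k}\le CJ$ by \eqref{count}. Letting $\tau\to0$ we obtain \eqref{tst2}. \qed

\subsection{\bf Curves and uniformly rectifiable sets}
\mbox{}\medskip

\noindent{\bf Proof of Corollary \ref{c:curve}:} A compact connected set is lower regular for $d=1$, with an absolute constant, and $\diam E\le\HH^1(E)$. Take $r=2\diam E$ in Theorem \ref{t:tst}. The left inequality follows from \eqref{tst1}. The right one follows from \eqref{tst2} and Theorem \ref{t:known}(c). \qed
\medskip

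\noindent{\bf Proof of Theorem \ref{t:ur}:} By \eqref{tst2} and Theorem \ref{t:known}(b), (i) implies (ii). If (ii) holds then, by \eqref{tst1}, $E$ is Ahlfors regular and $J(y,r)\le Cr^d$. So (i) follows from Theorem \ref{t:known}(a),(b).

Assume (i) and fix $\eps>0$. If $A$ is large, no Whitney cube $W$ with
$$A\ell_W\le\diam E,\qquad\vartheta(z_W,A\ell_W)\le A^{-2}$$
meets $Z_\eps$. Otherwise, rescaling by $\ell_W$ and letting $A\to\infty$, we contradict Proposition \ref{p:limit}(ii). Hence the integral in (iii) is at most $Cr^d+CK_{A,A^{-2}}(y,Cr)$, and (iii) follows from Theorem \ref{t:known}(b).

Assume (iii) and fix $A,\eps$. By Proposition \ref{p:limit}(i), again arguing by contradiction, there is $\delta>0$ such that
$$t\le\delta\diam E,\quad|Z_\delta\cap B(z,t/\delta)|\le\delta t^N\quad\Longrightarrow\quad\vartheta(z,At)\le\eps.$$
Thus every pair counted in $K_{A,\eps}(y,r)$ with $t=2^{-j}\le\delta\diam E$ satisfies $t^d\le\delta^{-1}t^{-k}|Z_\delta\cap B(z,t/\delta)|$. Summing as in \eqref{sume} we obtain, with constants depending on $\delta$,
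$$K_{A,\eps}(y,r)\le Cr^d+C\int_{Z_\delta\cap B(y,Cr)}\rho^{-k}dx\le Cr^d.$$
By Theorem \ref{t:known}(b), (i) holds. \qed

\section{\bf Tangent points}

\noindent{\bf Proof of Theorem \ref{t:tan}:} Since $\xi$ is locally bounded, the set $\mathcal G$ does not depend on the radius used in the definition of $S$. So we may rescale freely, and we assume that $r_0>4$. The function $S$ is lower semicontinuous, and hence $\mathcal G$ is a Borel set.
\medskip

\noindent{\bf Assertion 1.} \textit{The set $\mathcal G$ is a countable union of bi-Lipschitz images of subsets of $\R^d$, and almost every point of $\mathcal G$ is a tangent point.}
\medskip

If $z\in\mathcal G$ then $\sum_je(z,4t_j)^2<\infty$. By \eqref{decay} with $z'=z$ and a small fixed $\theta=2^{-n}$,
$$b_{j+n}(z)^2\le\tfrac12b_j(z)^2+Ce(z,4t_j)^2.$$
Hence $\sum_jb_j(z)^2<\infty$. It follows that $\mathcal G$ is a countable union of Borel sets $G$ such that, for some $l$, $\diam G\le t_l$ and $\sum_{j\ge l}b_j^2\le\eps_0^2$ on $G$. By Proposition \ref{p:chart}, each $G$ is bi-Lipschitz equivalent to a bounded subset of $\R^d$.

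For $z\in G$ we have $b(z,t)\to0$ as $t\to0$. So every subsequential limit of $t^{-2}\phi(z+tx)$ has the form $|\Pi x|^2/2$, with $\Pi$ of rank $k$. As $\phi$ is comparable to $\rho^2$, every blow-up of $E$ at $z$ is a $d$-plane. For almost every $z\in G$, let $P$ be the plane given by Theorem \ref{t:known}(d) for the set $G$. Since $G\subset E$, every blow-up of $E$ at $z$ contains $P$, and therefore equals $P$. Thus $z$ is a tangent point.
\medskip

\noindent{\bf Assertion 2.} \textit{Almost every tangent point belongs to $\mathcal G$.}
\medskip

Let $P$ range over a countable dense set of $d$-dimensional subspaces, and write $x=(x',x'')\in P\times P^\perp$. The tangent points are covered by countably many compact sets $F\subset E$ with the following property: for some $P$ and some $r<r_0/10$, we have $\diam F\le r$ and
\begin{equation}\label{cone}
|x''-z''|\le\tfrac1{10}|x'-z'|\qquad\forall z\in F,\ x\in E\cap B(z,10r).
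\end{equation}
Fix such a set and normalize so that $r=1$ and $0\in F$. It suffices to show that $\int_FS\,d\HH^d<\infty$.

By \eqref{cone} and Kirszbraun's theorem, $F$ lies in the graph $\Gamma$ of a $\frac1{10}$-Lipschitz map $\psi:P\to P^\perp$. Let $F'$ be the projection of $F$ on $P$ and put
$$h(x)=|x''-\psi(x')|,\qquad D(x)=\dist(x',F'),\qquad O=\{x\in B_4:h>D\}.$$
By \eqref{cone}, $h\le D/5$ on $E\cap B_8$. Applying this at a point of $E$ nearest to $x\in B_4$, we get $h\le\frac15(D+\rho)+2\rho$ in $B_4$. Also $\rho\le h+2D$, because $F\subset E$. Hence
$$h/3\le\rho\le3h\qquad\text{in }O.$$
The function $h$ is also comparable to $\dist(\cdot,\Gamma)$.

Let $v_\Gamma$ and $\xi_\Gamma$ be the functions $v$ and $\xi$ associated with the set $\Gamma$. By Lemma \ref{l:phi} and \eqref{veq}, $w=v_\Gamma$ satisfies the hypotheses of Proposition \ref{p:comp} in $O$, with $a\le C|\xi_\Gamma|$. Since $\Gamma$ is uniformly rectifiable, Theorem \ref{t:ur} gives $\int_Oa^2h^{-k}dx<\infty$.

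Take $\eta=\zeta\,\omega(h/(D+\tau))$, with $\omega$ as in \eqref{omega} and a cutoff function $\zeta$ supported in $B_4$ and equal to $1$ in $B_2$. Then $\eta$ has compact support in $O$ and
$$h|\nabla\eta|\le Ch+C\mathbf 1_{\{D+\tau\le h\le2(D+\tau)\}}.$$
For fixed $x'$, the function $D$ is constant and $h$ is the distance to a point in the $k$-dimensional space $P^\perp$. Integrating first in $x''$, we see that $\int h|\nabla\eta|h^{-k}dx$ is bounded independently of $\tau$. Letting $\tau\to0$ in \eqref{comp},
\begin{equation}\label{saw}
\int_{B_2\cap\{h>2D\}}\xi^2h^{-k}dx<\infty.
\end{equation}

Finally, since $F\subset\Gamma$,
$$\int_F|x-z|^{-N}d\HH^d(z)\le C\dist(x,F)^{-k}\le C\max\{h(x),D(x)\}^{-k}.$$
As $\xi$ is bounded in $B_2$, Fubini's theorem yields
$$\int_FS\,d\HH^d\le C\int_{B_2\cap\{h>2D\}}\xi^2h^{-k}dx+C\int_{B_2\cap\{0<h\le2D\}}D^{-k}dx.$$
The first term is finite by \eqref{saw}. In the second, the integral in $x''$ is bounded for each $x'$. This proves Assertion 2 and the theorem. \qed

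\section{\bf Appendix}

\noindent{\bf Proof of Proposition \ref{p:thick}:} (i) In this range $c_0|x-y|^{-\alpha}$ solves \eqref{eq} for every $y\in E$. Hence $U\ge c_0\rho^{-\alpha}$.

(ii) Let $0<\rho(x)<A\diam E$. By \eqref{sim} we may assume that $0\in E$ and $\rho(x)=|x|=1$. By lower regularity and Frostman's lemma there is a measure $\mu$ on $E\cap\bar B_1$, of mass at least $c$, such that $\mu(B(z,t))\le t^d$ for all $z,t$. Let $\mathbb G$ be the Green operator of $B_3$ and put $h=\mathbb G\mu$. Then
$$h(z)\le C\int_0^6\mu(B(z,t))\,t^{1-N}dt,\qquad\int_{\R^N}\mu(B(z,t))^qdz\le Ct^{N+d(q-1)}.$$
By Minkowski's inequality and \eqref{range},
$$\|h\|_{L^q(B_3)}\le C\int_0^6t^{1-k(q-1)/q}dt\le C.$$
Moreover $h(x)\ge c$, and $h\le C$ in $B(x,1/2)$. Therefore $\mathbb G(h^q)(x)\le C$.

Put $u=\eps h-\eps^q\,\mathbb G(h^q)$. In $B_3\setminus E$ we have $\Delta u=(\eps h)^q\ge(u_+)^q$, and $u\le\eps h\to0$ at $\partial B_3$. Let $\Omega'\Subset\Omega$ be smooth and let $U'$ be its boundary blow-up solution. Then $u-U'$ cannot have a positive maximum in $\Omega'\cap B_3$, so $u\le U'$ there. Passing to the limit along an exhaustion, we obtain $U(x)\ge c\eps-C\eps^q$. A small fixed $\eps$ gives the assertion. \qed

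\end{document}
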